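\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathsf a}
\newcommand{\B}{\mathsf b}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vv}[1]{\boldsymbol{#1}}

\title[Universality of the two-layer stationary distribution]{Universality of the two-layer stationary distribution for open exclusion processes with finite-range jumps}
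\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study exclusion processes on an interval with open boundaries whose jumps follow an arbitrary irreducible finite-range kernel with drift. Beyond nearest-neighbor jumps, no formula for the stationary distribution is known. We prove that near the triple point, in both the fan and the shock regions, the stationary height function converges to the top layer of a Brownian two-layer ensemble. This confirms for these models the universality prediction of Barraquand and Le Doussal. When the rates do not increase with the length of the jump, we also treat the whole maximal current phase. There the limit is the sum of a Brownian motion and an independent Brownian excursion, and the current on $L$ sites is $\frac14+\frac3{8L}+o(\frac1L)$ per unit drift.
\end{abstract}

\maketitle

\section{Introduction}

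\subsection{Exclusion process with open boundaries}
A \emph{kernel} of range $R$ is a function $p:\ZZ\to[0,\infty)$, supported in $\{1\le|z|\le R\}$, whose support generates the group $\ZZ$ and whose drift is $\sum_z zp(z)=1$. Any nonzero drift can be brought to $1$ by a reflection and a change of time. We say that $p$ is \emph{unimodal} if
\[
p(1)\ge p(2)\ge\cdots\quad\text{and}\quad p(-1)\ge p(-2)\ge\cdots.
\]
Let $L>2R$ and $0<\alpha,\beta\le1$. The open exclusion process with kernel $p$ is a Markov chain on the configurations $\vv\tau=(\tau_1,\dots,\tau_L)\in\Omega_L=\{0,1\}^L$. It is in contact with a reservoir of density $\alpha$ on the left and a reservoir of density $1-\beta$ on the right. Put $\tau_x=\alpha$ for $x\le0$ and $\tau_x=1-\beta$ for $x>L$. If at least one of $x,y$ lies in $\{1,\dots,L\}$, a particle moves from $x$ to $y$ at rate
\[
p(y-x)\,\tau_x(1-\tau_y).
\]
The chain is irreducible. We write $\mu_p$ for its stationary measure and $J_p$ for the stationary current, that is, the mean net rate at which particles enter from the left.

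The model goes back to Liggett \cite{Lig}, and its macroscopic density profile is known \cite{Bah}. The fluctuations around this profile are well understood for nearest-neighbor jumps, where the matrix method \cite{DEHP} applies. In the maximal current phase $\alpha,\beta>1/2$ they are not Gaussian and involve a Brownian excursion \cite{DEL,BW}. Near the triple point $\alpha=\beta=1/2$ there is a two-parameter family of limits. Barraquand and Le Doussal \cite{BLD} found this family and predicted that it describes all models of the KPZ class on an interval. The prediction was proved for nearest-neighbor jumps in \cite{BWW,BZ,WY}. Two-layer formulas for stationary measures appear in \cite{BCY,BLD2,Bryc,BZ}, and sharp approximations in \cite{SY1,SY3}. As far as we know, every earlier result of this kind concerns an exactly solvable model.

In this paper we prove the prediction for every kernel, and we obtain the excursion limit for every unimodal kernel. The kernel is fixed, and it need not be close to a nearest-neighbor one.

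\subsubsection{Liggett's condition}
For $\kappa\ge0$, the kernel $\delta_1+\kappa(\delta_1+\delta_{-1})$ gives the open ASEP with $q=\kappa/(1+\kappa)$ under Liggett's condition, with time sped up by $1+\kappa$. This is the process studied in \cite{Bryc}. An index $\kappa$ in place of $p$, as in $\mu_\kappa$ or $J_\kappa$, refers to this kernel. In particular, the index $0$ refers to the totally asymmetric process (TASEP).

\subsection{Notation}
The parameters $\alpha,\beta$ may depend on $L$. We define $u_L,v_L\in(-\infty,\infty]$ by
\[
\A=\frac{1-\alpha}{\alpha}=e^{-u_L/\sqrt L},\qquad \B=\frac{1-\beta}{\beta}=e^{-v_L/\sqrt L}.
\]
For $\alpha,\beta<1$ we put
\[
\theta=-\log(\A\B),\qquad \bar J=\frac{\alpha+\beta-1}{\theta},
\]
with $\bar J=\alpha\beta$ if $\theta=0$. The fan region is $\theta>0$ and the shock region is $\theta<0$. By the mean value theorem, $\bar J=\rho(1-\rho)$ for some $\rho$ between the two reservoir densities.

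We write $\nu_\rho$ for the Bernoulli product measure of density $\rho$ on $\Omega_L$, and $\nu=\nu_{1-\beta}$. The norm in $L^r(\nu)$ is $\|\cdot\|_r$. Let $C_0$ be the space of continuous functions on $[0,1]$ that vanish at $0$. With $\vv\tau$ we associate the piecewise linear function $S\in C_0$ given by
\[
S_{k/L}=\frac1{\sqrt L}\sum_{j=1}^k\left(\tau_j-\tfrac12\right).
\]
Let $Y_t$ be the net number of particles that have entered from the left by time $t$, and put
\[
X_t=\theta\,(Y_t-\bar Jt).
\]
Constants $c,C>0$ never depend on $L$.

\subsection{The two-layer ensemble and its limit}
By \cite[Theorem 1]{BZ}, which is the case $q=0$ of \cite[Theorem 1.1]{Bryc}, $\mu_0$ is the first marginal of the probability measure on $\Omega_L\times\Omega_L$ with weights
\begin{equation}\label{TL}
Q\begin{pmatrix}\vv\tau\\ \vv\xi\end{pmatrix}=\frac{\B^{\gamma_L}}{(\A\B)^{\min\gamma}},\qquad \gamma_k=\sum_{j=1}^k(\tau_j-\xi_j),\quad 0\le k\le L.
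\end{equation}
Let $B,B'$ be independent Brownian motions of variance $1/4$ on $[0,1]$. For $u,v\in\RR$, let $\HH^{u,v}$ be the process $B$ under the measure with density proportional to
\[
\exp\big((u+v)\min(B-B')-v(B_1-B'_1)\big).
\]
These are the processes of \cite{BLD}. By \eqref{TL} and Donsker's theorem, $S\Rightarrow\HH^{u,v}$ under $\mu_0$ whenever
\begin{equation}\label{window}
u_L\to u\in\RR,\qquad v_L\to v\in\RR.
\end{equation}

If $u+v>0$, then $\HH^{u,v}$ has the law of $\frac12(W+\eta-\eta_0)$, where $W$ is a Brownian motion of variance $1/2$ and $\eta$ is an independent process built as follows. Choose $(\eta_0,\eta_1)$ with density proportional to
\begin{equation}\label{ends}
e^{-ux-vy}\big(e^{-(x-y)^2}-e^{-(x+y)^2}\big),\qquad x,y>0,
\end{equation}
and join the two points by a Brownian bridge of variance $1/2$ conditioned to stay positive. This description extends the law of $\HH^{u,v}$ continuously to $[0,\infty]^2\setminus\{(0,0)\}$. When $u=\infty$ and $v<\infty$, we have $\eta_0=0$ and the density of $\eta_1$ is proportional to $ye^{-y^2-vy}$. Thus $\sqrt2\,\eta$ is a Brownian meander for $(u,v)=(\infty,0)$, and it is a Brownian excursion for $(u,v)=(\infty,\infty)$.

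Our first main result holds for all kernels.

\begin{theorem}\label{thm1}
Let $p$ be a kernel and assume \eqref{window}. Then under $\mu_p$,
\[
S\Rightarrow\HH^{u,v}\quad\text{in }C[0,1]\text{ as }L\to\infty.
\]
If $p$ is unimodal, then moreover the total variation distance between $\mu_p$ and the top marginal of \eqref{TL} tends to $0$.
\end{theorem}

The second main result covers the maximal current phase and its boundary. For $u,v\in[0,\infty]$ with $u+v>0$, put
\begin{equation}\label{I}
I_n(u,v)=\int_0^\infty\frac{x^ne^{-x^2/4}}{(x^2+u^2)(x^2+v^2)}\,dx,\qquad n=2,4,
\end{equation}
where a factor containing an infinite parameter is omitted.

\begin{theorem}\label{thm2}
Let $p$ be unimodal. Suppose that $\alpha,\beta\in[\frac12,1]$, and that $u_L\to u$ and $v_L\to v$ in $[0,\infty]$ with $u+v>0$. Then $S\Rightarrow\HH^{u,v}$ in $C[0,1]$ under $\mu_p$, and
\begin{equation}\label{current}
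\lim_{L\to\infty}L\left(J_p-\tfrac14\right)=\frac{I_4(u,v)}{16\,I_2(u,v)}.
\end{equation}
In particular, for fixed $\alpha,\beta\in(\frac12,1]$,
\[
S\Rightarrow\frac{\mathbb B+\mathbb B^{\rm ex}}{2\sqrt2},\qquad J_p=\frac14+\frac3{8L}+o\Big(\frac1L\Big),
\]
where $\mathbb B$ is a standard Brownian motion and $\mathbb B^{\rm ex}$ is an independent standard excursion. For fixed $\alpha>\beta=\frac12$, the excursion is replaced by a meander and $3/8$ by $1/8$.
\end{theorem}

Both theorems rest on a comparison of the dynamics with TASEP.

\begin{theorem}\label{thm3}
Let $p$ be a kernel and assume \eqref{window} with $u+v\ne0$. Start the process with kernel $p$ and TASEP from the same law $F_L\nu$, where $\sup_L\|F_L\|_r<\infty$ for every $r<\infty$. Let $t=TL^{3/2}$ with $T>0$ fixed. Then for every bounded continuous $\Phi:C_0\to\RR$ and every $\sigma\in[0,1)$,
\begin{equation}\label{compare}
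\EE^p\big[e^{-\sigma X_t}\Phi(S(t))\big]-\EE^0\big[e^{-\sigma X_t}\Phi(S(t))\big]\to0.
\end{equation}
\end{theorem}

Theorem \ref{thm3} is proved in Section \ref{sec:thm3} and Theorem \ref{thm2} in Section \ref{sec:thm2}. Theorem \ref{thm1} follows from Theorem \ref{thm3} and the lemmas of Section \ref{sec:proofs}.

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{lem:density}, the density $f=d\mu_p/d\nu$ is bounded in every $L^r(\nu)$. If $u+v=0$, the same lemma gives $\nu(f^2)\to1$. Then $\mu_p$ and $\mu_0$ both approach $\nu$ in total variation, and we are done.

If $u+v\ne0$, apply Theorem \ref{thm3} with $F_L=f$, $\sigma=0$ and a bounded Lipschitz $\Phi$. By stationarity,
\[
\mu_p(\Phi(S))=\EE^0\Phi(S(TL^{3/2}))+o(1).
\]
Let $L\to\infty$ and then $T\to\infty$. By Lemma \ref{lem:mix}, the right side approaches $\EE\,\Phi(\HH^{u,v})$.

If $p$ is unimodal, Lemmas \ref{lem:density} and \ref{lem:mono} show that Lemma \ref{lem:soft}(i) applies to the densities of $\mu_p$ and $\mu_0$. Their subsequential limits agree by the weak convergence just proved. Hence their difference tends to $0$ in $L^1(\nu)$.
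\end{proof}

\begin{remark}
Irreducibility is necessary. For $p=\frac12\delta_2$ the system splits into two independent copies of TASEP, and the correction to the maximal current is $3/(4L)$. We expect Theorem \ref{thm2} to hold without unimodality, but we do not prove this. The low and high density phases away from the triple point are not considered here.
\end{remark}

\subsection{Comparison with earlier methods}
The proof has three ingredients. First, the weight function of \cite{Bryc} comes from a self-duality function of the open ASEP (Lemma \ref{lem:dual}). Second, the gradient of this function satisfies a Harnack inequality uniformly in $\kappa\ge1$. This allows us to trap a unimodal process with a large nearest-neighbor symmetric part between two copies of ASEP. Third, the semigroup stays bounded when the size of the symmetric part is made complex, so the result can be continued analytically to the given kernel.

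Comparing a non-solvable exclusion process with TASEP through Duhamel's formula and a sector estimate is an idea of Quastel and Sarkar \cite{QS}, who work on $\ZZ$. We do not use their results. The local decomposition in Lemma \ref{lem:sector} is a version of the cycle decomposition in \cite{Var}. For $q=0$ our duality is the familiar skew time reversal of TASEP, and related dualities for $q>0$ appear in \cite{BC,CFG}. A different probabilistic interpretation of the weights of \cite{Bryc} is given in \cite{SY1}. Bounding mixing times by comparing currents is an idea from \cite{GNS,FS}. The second of these papers determines the order of the mixing time of ASEP near the triple point; we give direct proofs of the weaker statements that we need.

\section{Proofs}\label{sec:proofs}
We work with height functions
\[
h\in\cH=\{(h_0,\dots,h_L)\in\RR^{L+1}:|h_k-h_{k-1}|=\tfrac12\},\qquad \tau_k=\tfrac12+h_{k-1}-h_k.
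\]
For $x<y$, a jump from $x$ to $y$ adds $1$ to every $h_k$ with $x\le k<y$, and the opposite jump subtracts $1$. We identify $\Omega_L$ with $\{h\in\cH:h_0=0\}$, so that $S=-h/\sqrt L$. We write $\osc h=\max h-\min h$. If $e_k$ is the $k$-th unit vector and $h+e_k\in\cH$, we put $\nabla_kG(h)=G(h+e_k)-G(h)$.

Let $\cL_p$ be the generator on $\cH$ and $P_t$ its semigroup. The generator is linear in $p$, which defines $\cL_r$ for signed or complex $r$. We write $\cS=\cL_{\delta_1+\delta_{-1}}$, so that $\cL_\kappa=\cL_0+\kappa\cS$. The reversed kernel is $\check p(z)=p(-z)$. Its semigroup, with the same reservoirs, is $\check P_t$.

A function $G$ on $\cH$ has \emph{degree} $s\in\mathbb C$ if $G(h+c)=e^{sc}G(h)$ for $c\in\RR$. It is \emph{additive} if $G(h+c)=G(h)+c$. Such functions are determined by their values on $\Omega_L$, and
\begin{equation}\label{add}
\mu_p(\cL_pG)=J_p\quad\text{for additive }G.
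\end{equation}
We write $h\preceq h'$ if $h'-h$ has nonnegative integer entries. Monotonicity of functions on $\cH$ refers to this order.

We also use the basic coupling. Each pair $(x,y)$ has a Poisson clock of rate $p(y-x)$, and each ring carries a uniform variable that decides whether a reservoir site is occupied. If the reservoir densities of two copies are ordered, this coupling preserves the sitewise order $\vv\tau\le\vv\tau'$. We refer to this as attractiveness.

Let $\alpha,\beta<1$ and put $\langle F,G\rangle=\nu(FG)$. Call a pair $(F,G)$ \emph{admissible} if the degrees of $F$ and $G$ add up to $-\theta$, or if $F$ has degree $-\theta$ and $G$ is additive. For such pairs the reservoirs can be replaced by a closed system in equilibrium.

To see this, fix a large constant $n\ge R$. Take independent Bernoulli$(1-\beta)$ variables $\tau_j$ for $1-n\le j\le L+n$, and put $h_k=-\sum_{j=1-n}^k(\tau_j-\frac12)$. Let $\widehat\EE$ be the expectation divided by $\EE e^{-\theta h_0}$. Write $G^{xy}$ for $G$ evaluated after exchanging $\tau_x$ and $\tau_y$, and put $\cJ_{x,y}G=\tau_x(1-\tau_y)(G^{xy}-G)$. The factor $e^{-\theta h_0}$ tilts the variables $\tau_j$, $j\le0$, to density $\alpha$. Therefore, for admissible pairs,
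\begin{equation}\label{ext}
\langle F,\cL_rG\rangle=\sum_{x,y}r(y-x)\,\widehat\EE[F\,\cJ_{x,y}G].
\end{equation}
The measure $\widehat\EE$ is invariant under exchanges. Hence
\begin{equation}\label{form}
\cE(F,G):=-\langle F,\cS G\rangle=\sum_{k=0}^L\widehat\EE\big[\tau_k(1-\tau_{k+1})\nabla_kF\,\nabla_kG\big].
\end{equation}
In this sum $\widehat\EE$ can be replaced by $\nu$, with $\tau_0=\alpha$ and $\tau_{L+1}=1-\beta$. The same invariance gives
\[
\widehat\EE[F\cJ_{x,y}G]=\widehat\EE[G\cJ_{y,x}F]+\widehat\EE[FG(\tau_y-\tau_x)].
\]
When inserted into \eqref{ext}, the last term telescopes to reservoir sites. So if the degrees add up to $-\theta$, then
\begin{equation}\label{adj}
\langle F,\cL_pG\rangle=\langle\cL_{\check p}F,G\rangle-\theta\bar J\langle F,G\rangle.
\end{equation}

\begin{lemma}\label{lem:density}
Let $\alpha,\beta<1$ and start the process from $\nu$. Let $f_t$, $0\le t\le\infty$, be the density with respect to $\nu$ of the law of $\vv\tau(t)$, extended to a function of degree $-\theta$. Then $f_t=e^{-\theta\bar Jt}\check P_te^{-\theta h_0}$ for $t<\infty$, and $\nu(f_t^r)\le e^{r^2\theta^2L/8}$ for $r>0$ and $t\le\infty$. Moreover, for $G:\Omega_L\to\RR$,
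\begin{equation}\label{expid}
\EE_\nu\big[e^{-X_t}G(\vv\tau(t))\big]=\nu(G).
\end{equation}
\end{lemma}

\begin{proof}
The two identities follow by applying \eqref{adj} to $\langle e^{-\theta h_0},P_tG\rangle$ and to $\langle1,P_t(e^{-\theta h_0}G)\rangle$.

Couple two copies of the reversed process that differ at one site. The discrepancy remains single until it leaves the interval, so the net inflows from the left differ by at most $1$. Thus changing one site changes $\log f_t$ by at most $|\theta|$. Since $\nu(\log f_t)\le0$, the moment bound is the Azuma--Hoeffding inequality.
\end{proof}

We record two consequences. First, suppose that $u_L,v_L$ are bounded and that the initial density is bounded in $L^2(\nu)$. Then the Cauchy--Schwarz inequality gives, for every $r>0$,
\begin{equation}\label{osc}
\sup_{L,t}\EE\exp\big(r\osc h(t)/\sqrt L\big)<\infty.
\end{equation}
Second, let $\cT_tG(\vv\tau)=\EE_{\vv\tau}[e^{-\sigma X_t}G(\vv\tau(t))]$. This is the operator $e^{\sigma\theta\bar Jt}P_t$ acting on functions of degree $-\sigma\theta$. By \eqref{expid} and H\"older's inequality,
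\begin{align}
|\nu(F\,\cT_tG)|&\le\|F\|_{1/(1-s)}\|G\|_{1/s}&&\text{if }s=\operatorname{Re}\sigma\in(0,1),\label{holder}\\
\nu\cT_t&\le f_t^{1-\sigma}\nu&&\text{if }\sigma\in(0,1).\label{holder2}
\end{align}

\begin{lemma}\label{lem:mono}
If $p$ is unimodal, then $P_t$ and $\check P_t$ preserve nondecreasing functions of at most exponential growth. For such a function $G$, $P_tG$ is nondecreasing in $\alpha$ and in $\beta$. So is $J_p$.
\end{lemma}

\begin{proof}
Any pair $h\preceq h'$ is joined by single steps $h\mapsto h+e_k$. So it suffices to couple the jumps from $h$ and from $h+e_k$ so that the order is kept. This shows that $I+\delta\cL_p$ preserves nondecreasing functions for small $\delta$, and hence so does $P_t$.

Let $0<k<L$. The lower copy has $(\tau_k,\tau_{k+1})=(1,0)$ and the upper copy has $(0,1)$. Jumps that involve neither site are made together. A jump between the two sites makes the copies equal. For $y\notin\{k,k+1\}$, pair the jump $k\to y$ of the lower copy with $k+1\to y$ of the upper copy, and pair $y\to k+1$ of the lower copy with $y\to k$ of the upper copy. Paired jumps lead to the same height function, and we make them together at the smaller of the two rates. By unimodality the excess rate belongs to the shorter jump. This is either a right jump of the upper copy or a left jump of the lower copy, so it keeps the order.

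For $k\in\{0,L\}$ the copies differ at one end site. A jump involving this site makes them equal, raises the upper copy, or lowers the lower copy. The whole argument applies also to $\check p$.

Increasing $\alpha$ or $\beta$ increases the rates of right jumps and decreases those of left jumps. It therefore increases $\cL_pG$ for nondecreasing $G$, and Duhamel's formula gives the claim about $P_tG$. For $J_p$, take $G=h_0$.
\end{proof}

Let $\zeta_0,\dots,\zeta_L$ be independent, with $\PP(\zeta_k=m)=(1-q)q^m$ for $m\ge0$ and $q=\kappa/(1+\kappa)$. Put
\[
M_\kappa(\gamma)=\min_{0\le k\le L}(\gamma_k-\zeta_k).
\]
For integer $\gamma$ we have
\[
D(\gamma):=\PP(M_\kappa(\gamma)\ge0)=\prod_{k=0}^L(1-q^{\gamma_k+1})\mathbf 1_{\gamma_k\ge0}.
\]
The series formula in \cite{Bryc} thus says that, for $0<\A\B<1$, the two-layer weight of ASEP is proportional to $\B^{\gamma_L}\EE(\A\B)^{-M_\kappa(\gamma)}$. We define
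\[
K_\phi(h,g)=\EE\,\phi(M_\kappa(h+g)),\qquad h,g\in\cH,
\]
where either $\phi(x)=x$, or $\phi(x)=e^{sx}$ with real $s$ and $qe^{|s|}<1$.

\begin{lemma}\label{lem:dual}
The generator $\cL_\kappa$ acts on $K_\phi(h,g)$ in the same way in the variable $h$ and in the variable $g$. The same holds for its semigroup.
\end{lemma}

\begin{proof}
The function $K_\phi$ is a convergent linear combination of vertical translates of $D(h+g)$. So we may consider $D(\gamma)$ with $\gamma=h+g$ integer. Let $\vv\tau,\vv\xi$ be the configurations of $h,g$.

Suppose that $\min\gamma\ge0$, and put $\omega(m)=1-q^{m+1}$. For $m\ge0$,
\[
(1+\kappa)\big(\omega(m+1)-\omega(m)\big)=q^{m+1}=-\kappa\big(\omega(m-1)-\omega(m)\big).
\]
With $\varphi(m)=q^{m+1}/\omega(m)$, the action in $h$ is therefore
\[
D(\gamma)\sum_{k=0}^L(\tau_k-\tau_{k+1})\varphi(\gamma_k).
\]
Since $\tau_0=\xi_0$ and $\tau_{L+1}=\xi_{L+1}$, the two actions differ by
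\[
D(\gamma)\sum_{k=1}^L(\tau_k-\xi_k)\big(\varphi(\gamma_k)-\varphi(\gamma_{k-1})\big).
\]
Every term vanishes, because $\tau_k\ne\xi_k$ implies $\gamma_k=\gamma_{k-1}$.

If $\min\gamma<0$, both actions are zero unless $\gamma$ has a single negative entry $\gamma_k=-1$. In that case $h$ and $g$ both have a strict local minimum at $k$, and they are raised there at the same rate.

The two actions commute, so their powers agree on $K_\phi$, and so do their exponentials.
\end{proof}

\begin{lemma}\label{lem:sector}
There is a constant $C_0\ge1$, depending only on $R$, with the following property. Let $\alpha,\beta<1$, $\kappa\ge1$ and $d=2R+\lceil\kappa\rceil+1$. Let $\phi(x)=x$, or $\phi(x)=e^{sx}$ with $|s|d\le\log2$. Let $G$ be a nonnegative combination of the functions $K_\phi(\cdot,g)$, and let $F$ be monotone with $(F,G)$ admissible. If $r$ is real, supported in $[-R,R]$, and $\sum_zzr(z)=0$, then
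\[
|\langle F,\cL_rG\rangle|\le C_0\,|r|\,|\cE(F,G)|,\qquad\text{where }|r|=\sum_z|r(z)|.
\]
\end{lemma}

\begin{proof}
We begin with a Harnack inequality. Let $I\subset\{0,\dots,L\}$ be an interval of at most $R$ points. Suppose that $h,h'$ agree off $I$, and that $h+e_k$ and $h'+e_{k'}$ lie in $\cH$, where $k,k'\in I$. We claim that
\begin{equation}\label{harnack}
|\nabla_kG(h)|\le C_R\,|\nabla_{k'}G(h')|.
\end{equation}
All the gradients have one sign, so we may take $G=K_\phi(\cdot,g)$. Put $\gamma=h+g$ and $\gamma'=h'+g$. The values of $\gamma$ and $\gamma'$ on $I$ differ from one another by integers of size at most $2R$. Raising $\gamma_k$ changes $M_\kappa(\gamma)$ exactly when $k$ is the unique minimizer. Hence
\[
|\nabla_kG(h)|=\sum_{y\in\gamma_k-\ZZ_{\ge0}}|\phi(y+1)-\phi(y)|\cdot(1-q)q^{\gamma_k-y}\cdot\prod_{j\ne k}\PP(\zeta_j<\gamma_j-y).
\]
Compare the term $y$ with the term $y-d$ in the same formula for $(h',k')$. The first factor changes by a ratio of at most $2$. The second is multiplied by at least $q^{d+2R}\ge e^{-1}2^{-4R-2}$. In the product, the factors with $j\notin I$ do not decrease, and the new factors with $j\in I$ are at least $1-q^{d-2R}\ge1-e^{-1}$. This proves \eqref{harnack}.

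For $z>0$ put
\[
\ell_{x,z}=\cJ_{x,x+z}-\sum_{k=x}^{x+z-1}\cJ_{k,k+1},\qquad
\ell_{x,-z}=\cJ_{x+z,x}+\sum_{k=x}^{x+z-1}\cJ_{k,k+1}.
\]
Since $r$ has mean zero, \eqref{ext} becomes
\[
\langle F,\cL_rG\rangle=\sum_{z\ne0}r(z)\sum_x\widehat\EE[F\,\ell_{x,z}G].
\]
Fix $x,z$. Let $\mathcal C$ be a class of extended configurations obtained from one another by permuting the sites $x,\dots,x+|z|$. All its members have the same weight. If $a,b$ are two of these sites, then $\sum_{\mathcal C}\cJ_{a,b}G=\sum_{\mathcal C}(\tau_b-\tau_a)G$. By telescoping, $\sum_{\mathcal C}\ell_{x,z}G=0$, and so
\[
\Big|\sum_{\mathcal C}F\,\ell_{x,z}G\Big|\le(R+1)2^{R+1}\,\osc_{\mathcal C}F\,\osc_{\mathcal C}G.
\]
The class is connected by nearest-neighbor exchanges $e$, whose number is bounded in terms of $R$. Those at bonds $k\notin\{0,\dots,L\}$ change neither $F$ nor $G$. For the others, the increments $|\nabla_eG|$ are comparable by \eqref{harnack}. Thus the right side is at most $C'_R\sum_e|\nabla_eF|\,|\nabla_eG|$. Sum over $\mathcal C$, $x$ and $z$. The lemma follows because all terms of \eqref{form} have the same sign.
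\end{proof}

We will also need two facts about $C_0$. Under \eqref{window}, the law of $h/\sqrt L$ under $\nu$ converges to the law $\mathbb W$ of a Brownian motion with drift, and $\mathbb W$ has full support in $C_0$.

\begin{lemma}\label{lem:soft}
{\rm(i)} Assume \eqref{window}. Let $\Psi_L$ be positive monotone functions of real degree $O(L^{-1/2})$, with $\nu(\Psi_L)$ bounded. As functions of $\omega=h/\sqrt L$, $h\in\Omega_L$, they have extensions to $C_0$ that are bounded by $Ce^{C\|\omega\|_\infty}$. Every subsequence of these extensions has a further subsequence that converges, uniformly on compact sets, to a continuous function.

{\rm(ii)} Let $s\ne0$ be real. A finite measure $\Pi$ on $C_0$ with $\int e^{|s|\|\omega\|_\infty}d\Pi<\infty$ is determined by the integrals $\int e^{s\min(\omega+g)}\Pi(d\omega)$, $g\in C_0$.
\end{lemma}

\begin{proof}
(i) If $h,h'\in\Omega_L$ and $m=\|h-h'\|_\infty$, then $h-m\preceq h'\preceq h+m$. So $\log\Psi_L$ is Lipschitz in $\omega$, uniformly in $L$. Extend it to $C_0$ with the same constant. The growth bound follows from $\nu(\|\omega\|_\infty\le1)\ge c$, and the Arzel\`a--Ascoli theorem applies.

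(ii) By adding constants and taking increasing limits in $g$, we know the integrals of
\[
e^{s\min(g_0,Z)},\qquad Z=\min_{1\le i\le m}(\omega(x_i)+g_i),
\]
for all $0<x_1<\dots<x_m\le1$ and all real $g_i$. The right derivative at $g_0=0$ is $s\,\Pi(Z>0)$. This determines the finite-dimensional distributions.
\end{proof}

\subsection{Estimates for nearest-neighbor jumps}

\begin{lemma}\label{lem:tasep}
Let $u_L,v_L$ be bounded. Then $J_0=\frac14+O(1/L)$, and replacing $u_L$ by $u_L+\delta$, with $0<\delta\le1$, increases $J_0$ by at least $c\delta/L$. For TASEP started from any $h$, and for all $t\ge0$,
\begin{equation}\label{var}
\EE_h\big(\min h(t)-\min h-J_0t\big)^2\le C(L+t/\sqrt L).
\end{equation}
\end{lemma}

\begin{proof}
Let $h$ and $g$ be independent and stationary for the parameters $(\alpha',\beta)$ and $(\alpha,\beta)$, where $\alpha'=\frac12+O(L^{-1/2})$. Apply \eqref{add} to $\min(h+g)$ in each variable and use Lemma \ref{lem:dual}. This gives
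\[
J_0'-J_0=(\alpha'-\alpha)\,\PP(h_k+g_k>0\text{ for }1\le k\le L).
\]
By attractiveness, both laws lie between the product measures of densities $\frac12\pm C/\sqrt L$. By the usual estimate for a random walk to stay positive, the probability is therefore between $c/\sqrt L$ and $C/\sqrt L$. This proves the claim about $\delta$. Taking $\alpha'=1-\beta$, for which $J_0'=\beta(1-\beta)$, gives $J_0=\frac14+O(1/L)$.

Put $U(h)=\int\min(h+g)\,\mu_0(dg)$. Then $|U(h)-\min h|\le C\sqrt L$, and $\cL_0U=J_0$ by Lemma \ref{lem:dual}. So
\[
N_t=U(h(t))-U(h)-J_0t
\]
is a martingale with jumps of size at most $1$. We claim that $\sup_h\EE_h|N_t|\le C\sqrt L$ for $t\le L^{3/2}$. Since $N_t$ has mean zero, it suffices to bound either its negative or its positive part.

Suppose first that $u_L+v_L\ge1$, and let $h'$ be a copy started from $\nu$. By Lemma \ref{lem:mono}, $\min h(t)-\min h$ stochastically dominates
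\begin{equation}\label{lower}
Y'_t-\osc h'(0)-\osc h'(t).
\end{equation}
By \eqref{expid}, $\EE(Y'_t-\bar Jt)_-\le1/\theta\le\sqrt L$. Together with \eqref{osc} and $J_0-\bar J=O(1/L)$, this bounds the negative part. In general, increase $\alpha$ until $u_L+v_L\ge1$. This increases the heights, so the first case bounds the positive part. The claim is proved.

By the strong Markov property, $\EE(|N_{L^{3/2}}-N_{\varrho-}|\mid\mathcal F_\varrho)\le C\sqrt L$ for all stopping times $\varrho\le L^{3/2}$. The John--Nirenberg inequality \cite[Chapter VI]{DM} turns such a bound into $\EE_hN_{L^{3/2}}^2\le CL$. Orthogonality of martingale increments gives \eqref{var}.
\end{proof}

\begin{lemma}\label{lem:flush}
Let $h,h'$ be copies of ASEP with the same $\kappa$ under the basic coupling, with $\alpha\le\alpha'$ and $1-\beta\le1-\beta'$. Put $\Delta=h'-h$. If the sets of values of $\Delta(0)$ and $\Delta(t)$ are disjoint, then $\vv\tau(t)\le\vv\tau'(t)$.
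\end{lemma}

\begin{proof}
To a site $k$ with $\tau_k=1$ and $\tau'_k=0$, attach the level $\Delta_k$. The coupling never creates such a discrepancy. It can move only to a neighboring site where the copies agree, and the move changes $\Delta$ only at the bond that is crossed. Its level is therefore constant until it disappears. Under the hypothesis, none is left at time $t$.
\end{proof}

\begin{lemma}\label{lem:mix}
Assume \eqref{window}, and start TASEP from laws whose densities are bounded in $L^2(\nu)$. For bounded Lipschitz $\Phi$,
\[
\lim_{T\to\infty}\limsup_{L\to\infty}\big|\EE^0\Phi(S(TL^{3/2}))-\EE\,\Phi(\HH^{u,v})\big|=0.
\]
\end{lemma}

\begin{proof}
Couple the process with stationary copies $\vv\tau^-\le\vv\tau^+$ in which $u_L$ is replaced by $u_L-\delta$ and $u_L+\delta$. Let $t=TL^{3/2}$ with $T\ge1$. By Lemma \ref{lem:tasep} and \eqref{osc}, both $\min(h^+-h)(t)$ and $\min(h-h^-)(t)$ are at least $c\delta T\sqrt L$, up to an error of $L^2$ norm $O(\sqrt{TL})$. The initial differences are $O(\sqrt L)$ in $L^2$.

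By Lemma \ref{lem:flush} and Chebyshev's inequality, $\vv\tau^-(t)\le\vv\tau(t)\le\vv\tau^+(t)$ with probability at least $1-C_\delta/T$. On this event $\|S-S^+\|_\infty\le S^+_1-S^-_1$ at time $t$. Now $S^\pm\Rightarrow\HH^{u\pm\delta,v}$, and the mean of $S^+_1-S^-_1$ tends to $\EE\HH_1^{u+\delta,v}-\EE\HH_1^{u-\delta,v}$. Let $T\to\infty$ and then $\delta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}\label{sec:thm3}
In the first three steps $\sigma\in(0,1)$ is fixed. We write $\cT^p_t$ or $\cT^\kappa_t$ to indicate the kernel. Let $\chi,\chi':C_0\to[0,1]$ be continuous and not identically zero. Define measures on $\Omega_L$ by
\[
\pi(dg)=\chi(g/\sqrt L)\,\nu(dg),\qquad \pi'(dg')=\chi'(g'/\sqrt L)\,\nu_\beta(dg'),
\]
and put
\begin{equation}\label{FG}
G^\kappa(h)=\int\EE\,e^{-\sigma\theta M_\kappa(h+g)}\,\pi(dg),\qquad
F^\kappa(h)=\int\EE\,e^{(1-\sigma)\theta M_\kappa(-h+g')}\,\pi'(dg').
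\end{equation}
These functions have degrees $-\sigma\theta$ and $-(1-\sigma)\theta$, and they are monotone in the same direction. Since $\EE e^{\pm\theta\max\zeta}\to1$, the ratios $F^\kappa/F^0$ and $G^\kappa/G^0$ tend to $1$ uniformly. By \eqref{holder} and positivity, changing $\kappa$ in $F^\kappa$ or $G^\kappa$ therefore changes $\langle F^\kappa,\cT_tG^\kappa\rangle$ by $o(1)$.

\subsubsection{Comparison of ASEP with TASEP}
We show that for fixed $\kappa$,
\begin{equation}\label{step1}
\langle F^0,(\cT^\kappa_t-\cT^0_t)G^\kappa\rangle\to0.
\end{equation}
By Duhamel's formula, the left side equals
\[
-\kappa\int_0^t\cE\big((\cT^0_s)^*F^0,\cT^\kappa_{t-s}G^\kappa\big)\,ds,
\]
where $\cT_s^*=e^{-(1-\sigma)\theta\bar Js}\check P_s$ by \eqref{adj}.

By Lemma \ref{lem:dual}, $\cT^\kappa_{t-s}G^\kappa$ is given by \eqref{FG} with $\pi$ replaced by $\pi\cT^\kappa_{t-s}$. By \eqref{holder2} and Lemma \ref{lem:density}, the density of this measure with respect to $\nu_{1/2}$ is bounded in every $L^r$, uniformly in $L$ and $s$. Under the reversed dynamics, $-h$ evolves by the forward dynamics with parameters $(1-\alpha,1-\beta)$. This change replaces $(\theta,\bar J,\nu)$ by $(-\theta,\bar J,\nu_\beta)$. So the same statements hold for $(\cT^0_s)^*F^0$ and $\pi'$.

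Now let $h,g,g'$ be independent with law $\nu_{1/2}$, and independent of $\zeta$. Raising $h_k$ changes $M_\kappa(h+g)$ only if $k$ is the unique minimizer of $h+g-\zeta$. It changes $\min(-h+g')$ only if $k$ is a minimizer of $-h+g'$. Let $A_k$ and $A'_k$ be the events that $k$ is a minimizer of these two sequences, respectively. By \eqref{form} and H\"older's inequality, the integrand is at most
\begin{equation}\label{overlap}
C\theta^2\,\PP\Big(\bigcup_kA_k\cap A'_k\Big)^{3/4}.
\end{equation}
Here we used that the product of the three densities and the two exponential factors is bounded in $L^4$.

Given $g,g',\zeta$, the event $A_k$ is increasing in the increments of $h$ taken in the directions away from $k$, and $A'_k$ is decreasing in them. Harris's inequality gives $\PP(A_k\cap A'_k)\le\PP(A_k)\PP(A'_k)$. On $A_k$, the lazy walk $h+g$ stays at or above $h_k+g_k-\zeta_k$ on both sides of $k$. A lazy walk of $m$ steps stays at or above $-a$ with probability at most $C(a+1)/\sqrt{m+1}$. Hence $\PP(A_k)$, and likewise $\PP(A'_k)$, is at most $C((k+1)(L-k+1))^{-1/2}$.

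It follows that \eqref{overlap} is at most $CL^{-1}(L^{-1}\log L)^{3/4}=o(L^{-3/2})$. This proves \eqref{step1}.

\subsubsection{Kernels with a large symmetric part}
Define a symmetric function $\varsigma$ by $\varsigma(\pm1)=1$, $\varsigma(\pm j)=1/(8RC_0j)$ for $2\le j\le R$, and $\varsigma=0$ elsewhere. Put $p_z=p+z\varsigma$. There is $z_0\ge2$ such that, for $z\ge z_0$, $p_z$ is a unimodal kernel and
\[
\cL_{p_z}=\cL_0+z\cS+\cL_r,\qquad \sum_jjr(j)=0,\qquad C_0|r|\le z/2.
\]
Fix such a $z$ and let $\kappa\ge1$. Duhamel's formula gives
\[
\langle F^0,(\cT^{p_z}_t-\cT^\kappa_t)G^\kappa\rangle
=\int_0^t\big((\kappa-z)\,\cE(F_s,G_s)+\langle F_s,\cL_rG_s\rangle\big)\,ds,
\]
with $F_s=(\cT^{p_z}_s)^*F^0$ and $G_s=\cT^\kappa_{t-s}G^\kappa$. By Lemma \ref{lem:mono}, these functions are monotone in the same direction, so $\cE(F_s,G_s)\ge0$. By Lemmas \ref{lem:dual} and \ref{lem:sector}, for large $L$,
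\[
|\langle F_s,\cL_rG_s\rangle|\le\tfrac z2\,\cE(F_s,G_s).
\]
So the integral is nonnegative for $\kappa=2z$ and nonpositive for $\kappa=z/2$. Together with \eqref{step1}, this yields
\begin{equation}\label{step2}
\langle F^0,(\cT^{p_z}_t-\cT^0_t)G^0\rangle\to0.
\end{equation}

\subsubsection{General test functions}
Keep $z\ge z_0$ fixed. By Lemma \ref{lem:mono} and \eqref{holder}, Lemma \ref{lem:soft}(i) applies to $\cT^{p_z}_tG^0$ and $\cT^0_tG^0$. Let $\psi$ and $\psi^0$ be their limits along a subsequence. Since $\chi'$ is arbitrary and $\mathbb W$ and its reflection have full support, \eqref{step2} gives
\[
\int e^{(1-\sigma)(u+v)\min(g'-\omega)}\big(\psi(\omega)-\psi^0(\omega)\big)\,\mathbb W(d\omega)=0,\qquad g'\in C_0.
\]
By Lemma \ref{lem:soft}(ii), $\psi=\psi^0$. Hence $\|(\cT^{p_z}_t-\cT^0_t)G^0\|_2\to0$. So the integrals of $G^0$ against the measures $(F_L\nu)\cT^{p_z}_t$ and $(F_L\nu)\cT^0_t$ differ by $o(1)$.

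By \eqref{holder}, each of these measures gives a set $E$ mass at most $C\nu(E)^\sigma$. As measures on $C_0$ they are therefore tight, with bounded exponential moments of all orders. Since $\chi$ is arbitrary, Lemma \ref{lem:soft}(ii) shows that their limits along any subsequence agree. This proves \eqref{compare} for the kernels $p_z$, $z\ge z_0$, and $0<\sigma<1$.

\subsubsection{Analytic continuation}
Put
\[
\Xi_L(z,\sigma)=\nu\big(F_L\,(\cT^{p_z}_t-\cT^0_t)\Phi(S)\big).
\]
Here $\cT_t^{p_z}$ is the exponential of the finite matrix $t(\cL_p+z\cL_\varsigma+\sigma\theta\bar J)$, acting on functions of degree $-\sigma\theta$. Thus $\Xi_L$ is entire in $(z,\sigma)$. We use Vitali's theorem three times: if a locally bounded sequence of analytic functions on a domain tends to $0$ on a segment, then it tends to $0$ on the domain.

First fix a real $z\ge z_0$. By \eqref{holder} and the previous step, $\Xi_L(z,\sigma)\to0$ in the strip $0<\operatorname{Re}\sigma<1$.

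Next fix $\sigma$ with $\operatorname{Re}\sigma=\frac12$. If $G$ has degree $-\sigma\theta$, then $(\overline G,G)$ is admissible. For symmetric $r$ put
\[
\mathcal D_r(G)=\frac12\sum_{x<y}r(y-x)\,\widehat\EE|G^{xy}-G|^2,
\]
and let $\bar p=(p+\check p)/2$. By \eqref{ext} and \eqref{adj}, for complex $z$,
\begin{equation}\label{diss}
\operatorname{Re}\big\langle\overline G,(\cL_p+z\cL_\varsigma+\sigma\theta\bar J)G\big\rangle=-\mathcal D_{\bar p}(G)-(\operatorname{Re}z)\,\mathcal D_\varsigma(G).
\end{equation}
The support of $p$ generates $\ZZ$. So for each $1\le j\le R$ we can fix a self-avoiding path from $0$ to $j$ with steps in the support of $\bar p$. The exchange of $x$ and $x+j$ is a product of boundedly many exchanges along the translated path. If $n$ is large enough, this path lies in the extended interval whenever the exchange affects $G$. The triangle inequality and the invariance of $\widehat\EE$ now give $\mathcal D_{\bar p}\ge c\,\mathcal D_\varsigma$, with $c>0$ independent of $L$.

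Hence \eqref{diss} is nonpositive in the half-plane $\operatorname{Re}z>-c$, and there $\cT^{p_z}_t$ is a contraction of $L^2(\nu)$. So $\Xi_L(\cdot,\sigma)$ is uniformly bounded in this half-plane. It tends to $0$ on $[z_0,\infty)$, and therefore $\Xi_L(0,\sigma)\to0$.

Finally, use \eqref{holder} for the kernel $p$. It extends the last convergence from the line $\operatorname{Re}\sigma=\frac12$ to the strip. This proves \eqref{compare} for $0<\sigma<1$.

\subsubsection{Case $\sigma=0$}
By Lemma \ref{lem:tasep} and \eqref{osc}, $\EE^0_\nu X_t^2$ is bounded. Also $\EE^0_\nu e^{-X_t}=1$. Hence
\[
\lim_{\sigma\downarrow0}\limsup_{L\to\infty}\EE^0_\nu(e^{-\sigma X_t}-1)^2=0.
\]
Expand the square and use \eqref{compare} with $F_L=\Phi=1$. We see that the same holds for $\EE^p_\nu$. By the Cauchy--Schwarz inequality we may now let $\sigma\downarrow0$ in \eqref{compare}. This completes the proof of Theorem \ref{thm3}. \qed

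\section{Proof of Theorem \ref{thm2}}\label{sec:thm2}
When $u$ or $v$ is infinite, Lemma \ref{lem:density} gives no useful bound. We approximate from below using Theorem \ref{thm1}, and we control the error by a one-sided comparison with ASEP.

We need the following formulas from \cite[Theorem 1 and Section 1.4]{BWes} and \cite{USW}. Let $\A,\B\in[0,1]$ with $\A\B<1$, and let $\lambda$ be close to $1$. Let $m_\lambda$ be the Askey--Wilson law with parameters $\A/\lambda$, $-q/\lambda$, $\B\lambda$, $-q\lambda$, and put $Z_L=\int(2+2y)^Lm_1(dy)$. Then
\begin{equation}\label{AW}
J_\kappa=\frac{Z_{L-1}}{Z_L},\qquad
\mu_\kappa\big(\lambda^{\sum_j(2\tau_j-1)}\big)=\frac1{Z_L}\int(\lambda+\lambda^{-1}+2y)^L\,m_\lambda(dy).
\end{equation}
In the variable $y=\cos\vartheta$, $0\le\vartheta\le\pi$, the continuous part of $m_\lambda$ is
\begin{equation}\label{AWd}
\frac{(1-\A\B)\,w\,\sin^2\vartheta}{|1-\A\lambda^{-1}e^{i\vartheta}|^2\,|1-\B\lambda e^{i\vartheta}|^2}\,d\vartheta,
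\end{equation}
where $w$ is a positive continuous function of $(\vartheta,\A,\B)\in[0,\pi]\times[0,1]^2$ and of $\lambda$. There are no atoms if $\A/\lambda\le1$ and $\B\lambda\le1$. If $\A=0$ and $\B\lambda>1$, there is one atom, at $\frac12(\B\lambda+(\B\lambda)^{-1})$, and its mass is $O(\B\lambda-1)$.

The next lemma is a routine consequence; compare \cite{BW,BWW}.

\begin{lemma}\label{lem:AW}
Fix $\kappa\ge0$, and let $\alpha,\beta$ be as in Theorem \ref{thm2}. Then \eqref{current} holds for $J_\kappa$. If $\alpha=1$ and $v<\infty$, then $\mu_\kappa(S_1)\to\EE\HH_1^{\infty,v}$.
\end{lemma}

\begin{proof}
By \eqref{AW},
\[
J_\kappa-\tfrac14=Z_L^{-1}\int(2+2y)^{L-1}\sin^2(\vartheta/2)\,m_1(dy).
\]
Substitute $\vartheta=x/\sqrt L$. Then $4^{-L}(2+2y)^L$ converges to $e^{-x^2/4}$ and is bounded by it. If $u>0$, the ratio $|1-\A e^{i\vartheta}|^2/(1-\A)^2$ is at least $1$ and tends to $1+x^2/u^2$. If $u=0$, the ratio $\sin^2\vartheta/|1-\A e^{i\vartheta}|^2$ is at most $1$ and tends to $1$. The same holds for $\B$ and $v$. Dominated convergence gives \eqref{current}.

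Now let $\A=0$ and $\lambda=e^{s/\sqrt L}$. For $s\le0$ the same calculation gives
\[
\mu_\kappa(e^{2sS_1})\to e^{s^2/4}\,\frac{I_2(\infty,v-s)}{I_2(\infty,v)}=\EE\,e^{2s\HH_1^{\infty,v}},
\]
because $I_2(\infty,v)=2\sqrt\pi\int_0^\infty ye^{-y^2-vy}dy$. Hence $S_1\Rightarrow\HH_1^{\infty,v}$.

For $s=1$ the density \eqref{AWd} is bounded. A possible atom has mass $O(L^{-1/2})$ and lies at $1+O(1/L)$. Since $Z_L\ge c\,4^L/\sqrt L$, the expectation $\mu_\kappa(e^{2S_1})$ is bounded. So $S_1$ is uniformly integrable, and its mean converges.
\end{proof}

From now on $p$ is unimodal, and we fix $\kappa\ge\max(1,C_0|p-\delta_1|)$. For a probability measure $\mu$ on $\Omega_L$, define the additive function
\[
U_\mu(g)=\int\EE\,M_\kappa(h+g)\,\mu(dh),\qquad g\in\cH.
\]

\begin{lemma}\label{lem:current}
Under the assumptions of Theorem \ref{thm2},
\begin{equation}\label{sub}
\cL_\kappa U_{\mu_p}\ge J_p\quad\text{and}\quad\cL_\kappa U_{\mu_\kappa}=J_\kappa\quad\text{on }\cH,
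\end{equation}
and \eqref{current} holds.
\end{lemma}

\begin{proof}
Put $G(h)=\EE M_\kappa(h+g)$. By Lemma \ref{lem:dual}, $\cL_\kappa U_\mu(g)=\mu(\cL_\kappa G)$. The equality in \eqref{sub} now follows from \eqref{add}.

For the inequality we may assume, by continuity, that $\alpha,\beta<1$. Since $\theta\ge0$, Lemmas \ref{lem:density} and \ref{lem:mono} show that $f=d\mu_p/d\nu$ is nonincreasing. Thus $\cE(f,G)\le0$. By \eqref{add} and Lemma \ref{lem:sector},
\[
\mu_p(\cL_\kappa G)-J_p=-\kappa\,\cE(f,G)-\langle f,\cL_{p-\delta_1}G\rangle\ge0.
\]
Integrating the inequality in \eqref{sub} against $\mu_\kappa$ gives $J_p\le J_\kappa$. By Lemma \ref{lem:AW}, this is the upper bound in \eqref{current}.

For the lower bound, suppose first that $u,v<\infty$. Start both the process and TASEP from $\mu_p$, and let $t=TL^{3/2}$ with $T\ge1$. By Lemma \ref{lem:tasep}, \eqref{osc} and \eqref{expid}, both $\EE^0X_t^2$ and $\EE^0e^{-X_t/2}$ are bounded in $L$. So for $0<\sigma\le\frac14$, Theorem \ref{thm3} gives
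\[
1-\sigma\EE^pX_t\le\EE^pe^{-\sigma X_t}=\EE^0e^{-\sigma X_t}+o(1)\le1-\sigma\EE^0X_t+C_T\sigma^2+o(1).
\]
Hence $\liminf(\EE^pX_t-\EE^0X_t)\ge0$. Now $\EE^pX_t=\theta t(J_p-\bar J)$, while $\EE^0X_t=\theta t(J_0-\bar J)+O(\sqrt T)$ by \eqref{var}. Since $\theta t\sim(u+v)TL$, we obtain
\[
\liminf_{L\to\infty} L(J_p-J_0)\ge-C/\sqrt T.
\]
Let $T\to\infty$ and use Lemma \ref{lem:AW}.

In general, replace $u_L,v_L$ by $\min(u_L,K)$ and $\min(v_L,K)$. By Lemma \ref{lem:mono} this does not increase $J_p$. The right side of \eqref{current} is continuous in $(u,v)$, so it remains to let $K\to\infty$.
\end{proof}

The last lemma says that the empty system fills up in time of order $L^{3/2}$.

\begin{lemma}\label{lem:fill}
Let $M\ge1$, $\alpha=1$ and $\frac12\le\beta\le\frac12+M/\sqrt L$. For every $\delta>0$ there are times $t=O(L^{3/2})$ with the following property. For large $L$, the configuration at time $t$ of ASEP started empty can be coupled to lie above a sample of $\nu_{1/2-4M/\sqrt L}$ with probability at least $1-\delta$.
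\end{lemma}

\begin{proof}
Let $M/\sqrt L\le\eps\le\frac18$ and $A\ge1$. Start the process $h$ from $\nu_{1/2-4\eps}$. We claim that at time $t=AL/\eps$ it can be coupled to lie above a sample of $\nu_{1/2-2\eps}$ with probability at least $1-C/A$.

Let $h^-$ be ASEP with reservoir densities $\frac12-2\eps$ and $\frac12-\eps$, started from $\nu_{1/2-\eps}$. Its law stays between $\nu_{1/2-2\eps}$ and $\nu_{1/2-\eps}$. For this process $\theta\le-4\eps$ and $\bar J\le\frac14-\eps^2$. So \eqref{expid} gives
\[
\EE\big(\max h^-(t)-(\tfrac14-\eps^2)t\big)_+\le C\eps L.
\]
To bound $h$ from below, use Lemma \ref{lem:mono} to compare it, as in \eqref{lower}, with ASEP with $u_L=1$ and $v_L=0$. For that process $\theta=L^{-1/2}$ and $\bar J\ge\frac14-\frac1{16L}$. By \eqref{expid} and \eqref{osc},
\[
\EE\big(\min h(t)-(\tfrac14-\tfrac1{16L})t\big)_-\le C\eps L.
\]
Also $\EE\max(h-h^-)(0)\le C\eps L$, and $(\eps^2-\frac1{16L})t\ge\frac12A\eps L$. The claim follows from Markov's inequality and Lemma \ref{lem:flush}.

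Apply the claim in turn for $\eps=\frac18,\frac1{16},\dots,\eps_0$, where $\eps_0\sqrt L\in[M,2M)$, and join the stages by attractiveness. The first stage starts from the empty configuration. With $A=A_0\sqrt{\eps/\eps_0}$, the total time is at most $CA_0L^{3/2}$ and the total probability of failure is at most $C/A_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{lem:current} and Theorem \ref{thm1}, it remains to prove the convergence of $S$ when $u$ or $v$ is infinite.

Suppose first that $\alpha=1$ and $v<\infty$. A superscript $K$ will indicate that $u_L$ has been replaced by a constant $K>0$. By Theorem \ref{thm1} and \eqref{osc}, the laws of $S$ under $\mu_p^K$ and $\mu_\kappa^K$ converge to the law of $\HH^{K,v}$ in the Wasserstein distance $W_1$ on $C_0$. By attractiveness and Lemma \ref{lem:AW}, the distance between the laws of $S$ under $\mu_\kappa^K$ and $\mu_\kappa$ is at most $\eps_K+o(1)$, where
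\[
\eps_K=\EE\HH_1^{\infty,v}-\EE\HH_1^{K,v}.
\]
By \eqref{ends}, $\eps_K\to0$ as $K\to\infty$. Since $M_\kappa$ is $1$-Lipschitz in the supremum norm,
\begin{equation}\label{close}
\sup_g\big|U_{\mu_p^K}(g)-U_{\mu_\kappa}(g)\big|\le(\eps_K+o(1))\sqrt L.
\end{equation}

Let $g(t)$ be ASEP with parameters $(1,\beta)$ started from the empty configuration $g_k(0)=k/2$, and let $\vv\xi(t)$ be its configuration. For every $h\in\Omega_L$ we have $\min(h+g(0))=0$. So $U_\mu(g(0))=O(\log L)$ for every $\mu$. By Lemmas \ref{lem:AW} and \ref{lem:current}, $J_\kappa-J_p=o(1/L)$. For $t=O(L^{3/2})$, \eqref{sub} therefore gives
\begin{equation}\label{key}
\EE\big[U_{\mu_\kappa}(g(t))-U_{\mu_p}(g(t))\big]\le C\log L+t(J_\kappa-J_p)=o(\sqrt L).
\end{equation}

Take configurations $\bar{\vv\tau}\le\vv\tau^K\le\vv\tau$ with laws $\nu$, $\mu_p^K$ and $\mu_p$, independent of $g(t)$. Let $N=h^K_L-h_L$ be the number of sites where $\vv\tau$ and $\vv\tau^K$ differ. Put
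\[
\Gamma=h^K_L+g_L(t)-\min(h^K+g(t))=\max_{0\le k\le L}\sum_{j=k+1}^L\big(1-\tau^K_j-\xi_j(t)\big).
\]
We have $h\preceq h^K$ and $M_\kappa(h+g(t))\le h_L+g_L(t)$. Hence
\[
M_\kappa(h^K+g(t))-M_\kappa(h+g(t))\ge(N-\Gamma)_+-\max\zeta.
\]
Take expectations and use \eqref{close} and \eqref{key}. We get
\begin{equation}\label{NG}
\EE(N-\Gamma)_+\le(\eps_K+o(1))\sqrt L.
\end{equation}

Fix $\delta>0$, and fix $M$ so that Lemma \ref{lem:fill} applies. Let $\bar{\vv\xi}$ have law $\nu_{1/2-4M/\sqrt L}$. By tightness, Donsker's theorem and the full support of Wiener measure, there are $c_\delta>0$ and sets $E_L\subset\Omega_L$ with $\nu(E_L)\ge1-\delta$ such that, for large $L$ and every fixed $\bar{\vv\tau}\in E_L$,
\[
\PP\Big(\max_{0\le k\le L}\sum_{j=k+1}^L(1-\bar\tau_j-\bar\xi_j)\le\delta\sqrt L\Big)\ge2c_\delta.
\]
Choose $t$ by Lemma \ref{lem:fill}, with probability of failure $c_\delta$. The variable $\Gamma$ is nonincreasing in $\vv\tau^K$ and in $\vv\xi(t)$. So on the event $\bar{\vv\tau}\in E_L$,
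\[
\PP\big(\Gamma\le\delta\sqrt L\mid\bar{\vv\tau},\vv\tau^K,\vv\tau\big)\ge c_\delta.
\]
Now \eqref{NG} yields
\[
\limsup_{L\to\infty}\PP(N>2\delta\sqrt L)\le\delta+\frac{\eps_K}{\delta c_\delta}.
\]
The constant $c_\delta$ does not depend on $K$, and $\|S-S^K\|_\infty=N/\sqrt L$. Letting $K\to\infty$ and then $\delta\to0$, we conclude that $S\Rightarrow\HH^{\infty,v}$.

The map $\tau_k\mapsto1-\tau_{L+1-k}$ preserves the kernel and interchanges $\alpha$ and $\beta$. It also interchanges the laws of $\HH^{u,v}$ and $\HH^{v,u}$. This settles the case $\beta=1$, $u<\infty$, and it reduces the remaining cases to those with $u=\infty$.

For these, use attractiveness to couple stationary configurations $\vv\tau^-\le\vv\tau\le\vv\tau^+$. If $v<\infty$, give $\vv\tau^-$ and $\vv\tau^+$ the parameters $(K,v_L)$ and $(\infty,v_L)$. If $v=\infty$, give them the parameters $(K,\infty)$ and $(\infty,K)$. By the cases already proved, the laws of both $S^-$ and $S^+$ tend to that of $\HH^{u,v}$ as $L\to\infty$ and then $K\to\infty$. Since $S_1^-\le S_1^+$, the difference $S^+_1-S^-_1$ tends to $0$ in probability in this iterated limit. It bounds $\|S-S^-\|_\infty$, so $S\Rightarrow\HH^{u,v}$.

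Finally, $I_4/I_2$ equals $6$ at $(\infty,\infty)$ and $2$ at $(\infty,0)$. This gives the constants $3/8$ and $1/8$.
\end{proof}

\end{document}
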